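\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\parskip=\smallskipamount

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\vE}{\mathcal E}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\aff}{\operatorname{aff}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dir}{\mathrm{dir}}
\newcommand{\rfl}{\mathrm{ref}}

\begin{document}

\title[Restriction lower bounds for toral eigenfunctions]
{Restriction lower bounds for toral eigenfunctions on almost every
curved hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
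\maketitle

\section{Introduction}

Let $\vp$ be a Laplace eigenfunction of frequency $\lambda$ on a
compact Riemannian manifold, and let $\Sigma$ be a hypersurface. The
ratio $\|\vp\|_{L^2(\Sigma)}/\|\vp\|_2$ is $O(\lambda^{1/4})$, and it
is $O(\lambda^{1/6})$ if $\Sigma$ has definite second fundamental form
\cite{BGT,Hu}. Both rates occur on the round sphere. The ratio may
also vanish, since $\Sigma$ may lie in the nodal set. On the flat
torus $\TT^d=\R^d/\Z^d$, curvature of $\Sigma$ is expected to rule out
both kinds of behaviour.

With $e(t)=e^{2\pi it}$, the eigenfunctions on $\TT^d$ are the sums
\begin{equation}\label{eq:phi}
\vp(x)=\sum_{m\in\vE}a_m e(m\cdot x),\qquad
\vE=\vE_\lambda=\{m\in\Z^d:|m|=\lambda\},
\end{equation}
and $\|\vp\|_2$ is the $\ell^2$ norm $\|a\|$. We regard them as
periodic functions and take our hypersurfaces in $\R^d$. These are
smooth and may have a boundary. We call $\Sigma$ \emph{curved} if its
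Gauss--Kronecker curvature is nowhere zero. Bourgain and Rudnick
\cite{BR} proved that if $d=2,3$ and $\Sigma$ is curved and real
analytic, then
\begin{equation}\label{eq:two}
c\|\vp\|_2\le\|\vp\|_{L^2(\Sigma)}\le C\|\vp\|_2
\qquad\text{for all $\vp$ with }\lambda>\Lambda,
\end{equation}
with positive constants $c,C,\Lambda$ depending on $\Sigma$. They
conjectured the same in every dimension \cite[Conjecture 1.9]{BR}.

The upper bound has recently been settled. Demeter \cite{De} proved it
for the paraboloid in $\TT^4$. Gao, Zhang and Zhang
\cite[Theorem 1.1]{GZZ} then showed that for every $d\ge2$ and every
smooth compact curved $\Sigma$,
\begin{equation}\label{eq:upper}
\|\vp\|_{L^2(\Sigma)}\le C_\Sigma\|\vp\|_2 .
\end{equation}

Much less is known about the lower bound when $d\ge4$; see
\cite[Section 2.2]{BGSZ}. A curved analytic hypersurface does not lie
in the nodal set once $\lambda$ is large \cite{BR1}, but the resulting
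lower bound is exponentially small in $\lambda$ \cite{BR}. Hezari and
Rivi\`ere \cite{HR} obtained \eqref{eq:two} along a density one
subsequence of any orthonormal eigenbasis. Burq, Germain, Sorella and
Zhu \cite{BGSZ} treated measures with Fourier decay
$|\xi|^{2-d-\ve}$, which a curved hypersurface has only when $d=2$. We
know of no earlier proof that any curved hypersurface in dimension
$d\ge4$ satisfies the lower bound in \eqref{eq:two}.

We prove that almost all of them do, in every dimension.

\begin{mainthm}
Let $d\ge2$, $k\ge2$, and let $\Sigma\subset\R^d$ be a smooth compact
curved hypersurface. Among the polynomial maps $F:\R^d\to\R^d$ of
degree at most $k$, let $\mathcal O$ be the open set of those which
embed $\Sigma$ as a curved hypersurface. Then for Lebesgue almost
every $F\in\mathcal O$ there are $c,C,\Lambda>0$ such that all
eigenfunctions on $\TT^d$ with $\lambda>\Lambda$ satisfy
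\[
c\|\vp\|_2\le\|\vp\|_{L^2(F(\Sigma))}\le C\|\vp\|_2 .
\]
More precisely, outside a subset of $\mathcal O$ of Hausdorff
codimension at least
\begin{equation}\label{eq:codim}
\binom{\lfloor k/2\rfloor+d-1}{d-1}-d+1\ \ge\ 1,
\end{equation}
such an estimate holds on every nonempty open subset of $F(\Sigma)$,
with constants depending on the subset.
\end{mainthm}

The identity belongs to $\mathcal O$. So almost every small quadratic
deformation of any given curved hypersurface satisfies the conjecture
of Bourgain and Rudnick. Since \eqref{eq:codim} tends to infinity with
$k$, the exceptional hypersurfaces, if there are any, have infinite
codimension. The upper bound in the theorem is \eqref{eq:upper}. Our
contribution is the lower bound, whose proof does not use
\eqref{eq:upper}.

There is a companion statement for algebraic hypersurfaces, starting
with cubics.

\begin{theorem}\label{thm:alg}
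Let $d\ge2$ and $k\ge3$. For almost every real polynomial $P$ of
degree at most $k$ in $d$ variables, every compact curved hypersurface
$\Sigma\subset\{P=0,\ \nabla P\ne0\}$ satisfies \eqref{eq:two}.
\end{theorem}

Both results follow from a statement about arbitrary families. Let $M$
be a manifold of dimension $d-1$, let $\Theta\subset\R^D$ be open, and
let $X:\Theta\times M\to\R^d$ be a smooth map such that each
$X_\theta=X(\theta,\cdot)$ is an embedding. Put
$\Sigma_\theta=X_\theta(M)$ and let $\nu_\theta(u)$ be a local choice
of unit normal. Moving $\theta$ in the direction $\tau\in\R^D$
displaces $\Sigma_\theta$ with normal velocity
\[
V_\tau(u)=\nu_\theta(u)\cdot\partial_\tau X_\theta(u).
\]

\begin{definition}
The family is \emph{$B$-flexible at $\theta_0$} if there are points
$u_1,\dots,u_B\in M$, at which $\Sigma_{\theta_0}$ has nonzero
curvature, such that for $\theta=\theta_0$ the linear map
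\[
\R^D\longrightarrow\bigoplus_{b=1}^B(\R\oplus T^*_{u_b}M),\qquad
\tau\longmapsto\big(V_\tau(u_b),\,dV_\tau(u_b)\big)_{1\le b\le B}
\]
is onto.
\end{definition}

In other words, the tangent planes at $B$ points can be shifted and
tilted independently of each other.

\begin{theorem}\label{thm:flex}
Let $d\ge2$ and $B\ge d+1$, and suppose that the family is
$B$-flexible at $\theta_0$. Then there are a ball $\Theta_0$ about
$\theta_0$, a constant $c>0$ and a set $Z\subset\Theta_0$ with
\[
\dim_H Z\le D-(B-d)
\]
such that for each $\theta\in\Theta_0\setminus Z$, all eigenfunctions
with $\lambda>\Lambda(\theta)$ satisfy
$\|\vp\|_{L^2(\Sigma_\theta)}\ge c\|\vp\|_2$.
\end{theorem}

Here is the idea of the proof. If $\vp$ nearly vanishes on a piece of
$\Sigma$, then each wave $e(m\cdot x)$ crossing that piece must be
cancelled by waves travelling in the mirror directions. This can be
written as $Ga\approx a$, where $G$ is a bounded matrix on
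$\ell^2(\vE)$ with entries of size $\lambda^{-(d-1)/2}$. One would
like to show that $G$ is small. But $\#\vE$ is about $\lambda^{d-2}$,
so the squared Hilbert--Schmidt norm of $G$ is about $\lambda^{d-3}$.
This suffices for $d=2$ and is borderline for $d=3$, where \cite{BR}
wins by a delicate estimate of exponential sums. For $d\ge4$ it is too
large by a power of $\lambda$.

We do not estimate $G$ itself. Instead we use that the \emph{same}
vector $a$ is almost fixed by the matrices $G^{(1)},\dots,G^{(B)}$
attached to $B$ different pieces of $\Sigma$. It is therefore almost
fixed by their product. The entries of the product are sums over paths
of length $B$ in $\vE$. If the pieces move independently, different
paths are almost orthogonal as functions of $\theta$, and the mean
square of the Hilbert--Schmidt norm is about
\[
(\#\vE)^{B+1}\lambda^{-(d-1)B}\approx\lambda^{d-2-B}.
\]
Each further piece thus gains a factor $\lambda^{-1}$. For $B=d+1$ we
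reach $\lambda^{-3}$, which is summable over the integers $\lambda^2$.

The supporting arguments have well known sources. The clustering of
lattice points and the induction on dimension in Lemma \ref{lem:gram}
go back to Connes \cite{Co}; variants appear in \cite{BR,BR1,BGSZ}.
The splitting into a direct and a reflected part is familiar from
quantum ergodic restriction theorems \cite{TZ,DZ}. Bounding an
exceptional set by averaging over a transversal family is a standard
device; see for instance \cite{PS}. What we add is the passage to a
product over several pieces.

Our results fall short of the full conjecture. We do not prove the
lower bound for \emph{every} curved hypersurface, and the method does
not identify any particular good one. In dimension $d\ge4$ the round
sphere remains open. So does the generic ellipsoid, since quadrics
depend on $d(d+3)/2$ parameters, while $(d+1)$-flexibility requires
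$d(d+1)$.

Theorem \ref{thm:flex} is proved in
Sections \ref{sec:lattice}--\ref{sec:lower}, and the other two
theorems are deduced from it in Section \ref{sec:families}.

\section{Lattice Points on Spheres}\label{sec:lattice}

Fixing $d-2$ coordinates and using the divisor bound for sums of two
squares gives the usual estimate
\begin{equation}\label{eq:count}
\#\vE_\lambda\ll_\ve\lambda^{d-2+\ve}.
\end{equation}

For $\rho\ge1$ and $S\subset\Z^d$, join two points of $S$ if their
distance is at most $\rho$. The connected components are the
\emph{$\rho$-clusters} of $S$. We write $\aff K$ for the affine span
of $K$. The following lemma is a qualitative form of one in \cite{Co}.

\begin{lemma}\label{lem:cluster}
Let $\mathcal S\subset\R^d$ be any sphere.

\noindent{\rm(i)} If $K\subset\mathcal S\cap\Z^d$ is nonempty and has
diameter at most $r$, then the diameter of $\mathcal S\cap\aff K$ is
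bounded in terms of $r$ and $d$.

\noindent{\rm(ii)} Every $\rho$-cluster of a subset of
$\mathcal S\cap\Z^d$ has cardinality and diameter bounded in terms of
$\rho$ and $d$.
\end{lemma}

\begin{proof}
(i) The set $\mathcal S\cap\aff K$ is determined by $K$. Indeed, if
two spheres contain $K$, the difference of their equations
$|x-x_0|^2-r_0^2=0$ is an affine function vanishing on $K$, hence on
$\aff K$. Up to translation there are only finitely many sets $K$.

(ii) Let $N_l$ be the supremum of $\#S$ over connected sets
$S\subset\Z^d$ which lie on some sphere and have $\dim\aff S\le l$.
Then $N_0=1$. Suppose that $N_{l-1}$ is finite, and let $S$ be such a
set with $\#S>N_{l-1}$. It contains a connected set $K$ with exactly
$N_{l-1}+1$ points. Then $\dim\aff K=l$, so $S\subset\aff K$, and $K$
has diameter at most $\rho N_{l-1}$. By (i) the diameter of $S$ is
bounded, and so is its cardinality. Hence $N_l$ is finite for all
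$l\le d$, and clusters have diameter at most $\rho N_d$.
\end{proof}

\section{The Fourier Transform of a Moving Hypersurface}
\label{sec:fourier}

Until the end of Section \ref{sec:lower} we work with a family that is
$B$-flexible at $\theta_0$. We identify a neighbourhood of each $u_b$
with an open subset of $\R^{d-1}$, fix a smooth unit normal there, and
put $\nu_b=\nu_{\theta_0}(u_b)$. We denote by $\Theta_1$ a small ball
about $\theta_0$. It will be shrunk finitely many times in this
section and the next, and all functions of $\theta$ are smooth near
its closure. Implied constants may depend on the family and on the
choices made in these two sections, but not on $\lambda$ or on
$\theta\in\Theta_1$.

Let $\Gamma_b$ be the double cone of nonzero vectors making an angle
at most $\gamma$ with the line $\R\nu_b$, where $\gamma<\pi/4$ is
small. Since the curvature at $u_b$ is nonzero,
$(\theta,u)\mapsto(\theta,\nu_\theta(u))$ is a local diffeomorphism at
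$(\theta_0,u_b)$. Hence, for $\theta\in\Theta_1$ and
$\eta\in\Gamma_b$, the function $u\mapsto\eta\cdot X_\theta(u)$ has
exactly one critical point $y_b(\theta,\eta)$ in a fixed neighbourhood
of $u_b$. This point is nondegenerate, depends smoothly on
$(\theta,\eta)$, and depends on $\eta$ only through the line $\R\eta$.
The critical value
\[
h_b(\theta,\eta)=\eta\cdot X_\theta\big(y_b(\theta,\eta)\big)
\]
is odd and homogeneous of degree one in $\eta$.

Flexibility is used only in the following lemma.

\begin{lemma}\label{lem:phase}
If $\gamma$ and $\Theta_1$ are small enough, then for all
$\boldsymbol\eta=(\eta_b)$ and
$\tilde{\boldsymbol\eta}=(\tilde\eta_b)$ in
$\Gamma_1\times\dots\times\Gamma_B$ the function
\[
\Psi(\theta)=\sum_{b=1}^B
\big(h_b(\theta,\eta_b)-h_b(\theta,\tilde\eta_b)\big)
\]
satisfies on $\Theta_1$, for every multi-index $\alpha$,
\[
|\nabla\Psi|\gg|\boldsymbol\eta-\tilde{\boldsymbol\eta}|,\qquad
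|\partial^\alpha\Psi|\ll_\alpha
|\boldsymbol\eta-\tilde{\boldsymbol\eta}| .
\]
\end{lemma}

\begin{proof}
Since $y_b$ is a critical point, for $\eta$ near $\nu_b$ we have
\[
\partial_\tau h_b(\theta,\eta)
=\eta\cdot(\partial_\tau X_\theta)(y_b)
=|\eta|\,V_\tau\big(y_b(\theta,\eta)\big).
\]
Differentiate in $\eta$ at $(\theta_0,\nu_b)$. In the direction
$\nu_b$ we get $V_\tau(u_b)$. In a direction $\xi\perp\nu_b$ we get
$dV_\tau(u_b)(\partial_\xi y_b)$, and $\xi\mapsto\partial_\xi y_b$ is
an isomorphism from $\nu_b^\perp$ to $T_{u_b}M$. So flexibility says
that
$\tau\mapsto(\nabla_\eta\partial_\tau h_b(\theta_0,\nu_b))_b$ maps
$\R^D$ onto $(\R^d)^B$. Its transpose is then injective: with
$L_b=\partial_\eta\nabla_\theta h_b(\theta_0,\nu_b)$,
\begin{equation}\label{eq:inj}
\Big|\sum_bL_b\xi_b\Big|\gg|\boldsymbol\xi|
\qquad\text{for all }\boldsymbol\xi\in(\R^d)^B .
\end{equation}

Next, let $R$ be smooth and homogeneous of degree one on $\Gamma_b$,
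with $\|\partial_\eta R\|\le\delta$. We claim that
\begin{equation}\label{eq:lip}
|R(\eta)-R(\tilde\eta)|\le2\delta|\eta-\tilde\eta|
\qquad(\eta,\tilde\eta\in\Gamma_b).
\end{equation}
If $\eta,\tilde\eta$ lie in the same half of the cone, this follows
from convexity. If they lie in opposite halves, then
$\eta\cdot\tilde\eta\le0$, so
$|\eta|+|\tilde\eta|\le2|\eta-\tilde\eta|$, while
$|R(\eta)|\le\delta|\eta|$ by Euler's identity.

Taking $R=\partial_\theta^\alpha h_b$ gives the upper bounds. For the
lower bound take $R=\nabla_\theta h_b(\theta,\eta)-L_b\eta$. Its
derivative in $\eta$ is homogeneous of degree zero and vanishes at
$(\theta_0,\pm\nu_b)$. Thus $\delta$ is as small as we please when
$\gamma$ and $\Theta_1$ are small, and \eqref{eq:inj}, \eqref{eq:lip}
give the result.
\end{proof}

We now fix $\gamma$. Choose a small ball $U_b$ about $u_b$, and shrink
$\Theta_1$, so that $\nu_\theta(u)$ makes an angle at most $\gamma/2$
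with $\nu_b$ for $u\in U_b$ and $\theta\in\Theta_1$. For
$w\in C_c^\infty(U_b)$ put
\[
I_\theta[w](\eta)=\int w(u)\,e\big(-\eta\cdot X_\theta(u)\big)\,du .
\]
Let $\pi_\nu$ be the orthogonal projection onto $\nu^\perp$.

\begin{lemma}\label{lem:stat}
The following estimates hold uniformly for $w$ in a bounded subset of
$C_c^\infty(U_b)$.

\noindent{\rm(i)} If $|\pi_{\nu_\theta(u)}\eta|\ge\delta|\eta|$ for all
$u\in\supp w$, then
$I_\theta[w](\eta)\ll_{\delta,N}(1+|\eta|)^{-N}$ for every $N$. This
applies in particular to all $\eta\notin\Gamma_b$.

\noindent{\rm(ii)} If $\eta\in\Gamma_b$ and $|\eta|\ge1$, then
\[
I_\theta[w](\eta)=e\big(-h_b(\theta,\eta)\big)\,\beta(\theta,\eta),
\qquad
\partial_\theta^\alpha\beta\ll_\alpha|\eta|^{-(d-1)/2}.
\]
\end{lemma}

\begin{proof}
This is the method of stationary phase \cite[Section 7.7]{Ho}. In (i)
the gradient of the phase is $\gg\delta|\eta|$, and we integrate by
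parts. In (ii), insert a cutoff to a small neighbourhood of
$y_b(\theta,\eta)$. The complementary part is $O(|\eta|^{-N})$,
together with its $\theta$-derivatives. Near the critical point, the
Morse lemma with parameters turns
$\eta\cdot X_\theta(u)-h_b(\theta,\eta)$ into $|\eta|$ times a fixed
nondegenerate quadratic form. After this change of variables $\theta$
occurs only in the amplitude, so each $\theta$-derivative obeys the
usual bound $|\eta|^{-(d-1)/2}$.
\end{proof}

\section{Restriction of Transversal Waves}\label{sec:trans}

In this section and the next we fix $b$ and omit it from the notation.
The Gauss map of $\Sigma_{\theta_0}$ is open on $U=U_b$, so there are
$d$ points of $U$ whose normals form a basis of $\R^d$. List these
normals and their negatives as $\omega_1,\dots,\omega_{2d}$. There is
$\kappa>0$ such that
\begin{equation}\label{eq:cover}
\max_j\ m\cdot\omega_j\ge3\kappa|m|\qquad\text{for all }m\in\R^d .
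\end{equation}
Choose balls $W_j\subset U$, and shrink $\Theta_1$, so that one of the
vectors $\pm\nu_\theta(u)$ is within $\kappa/4$ of $\omega_j$ whenever
$u\in W_j$ and $\theta\in\Theta_1$. Fix nonzero functions
$0\le\chi_j\in C_c^\infty(W_j)$, and put
\[
\vE_j^+=\{m\in\vE:m\cdot\omega_j\ge2\kappa\lambda\},\qquad
\vE_j^-=\{n\in\vE:n\cdot\omega_j\le-\kappa\lambda\}.
\]

\begin{lemma}\label{lem:decay}
Suppose that $m\in\vE_j^+$ and $n\in\vE\setminus\vE_j^-$, or that
$m,n\in\vE_j^-$. Then for every $N$, uniformly for $w$ in a bounded
subset of $C_c^\infty(W_j)$,
\[
I_\theta[w](m-n)\ll_N(1+|m-n|)^{-N}.
\]
\end{lemma}

\begin{proof}
In both cases $|(m+n)\cdot\omega_j|\ge\kappa\lambda$. Hence
$|(m+n)\cdot\nu|\ge\kappa\lambda/2$ for $\nu=\nu_\theta(u)$,
$u\in W_j$. Since $(m-n)\cdot(m+n)=0$,
\[
|(m-n)\cdot\nu|\,|(m+n)\cdot\nu|
=|\pi_\nu(m-n)\cdot\pi_\nu(m+n)|\le2\lambda|\pi_\nu(m-n)| .
\]
Thus $|m-n|\le(1+4/\kappa)|\pi_\nu(m-n)|$, and
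Lemma \ref{lem:stat}(i) applies.
\end{proof}

Define $R_{j,\theta}^\pm:\ell^2(\vE_j^\pm)\to L^2(\supp\chi_j,du)$ by
\[
(R_{j,\theta}^\pm a)(u)=\sum_{m\in\vE_j^\pm}a_m\,
e\big(m\cdot X_\theta(u)\big).
\]
Take $0\le w\in C_c^\infty(W_j)$ equal to $1$ on $\supp\chi_j$. Then
$\|R_{j,\theta}^\pm a\|^2\le\sum_{m,n}\bar a_ma_nI_\theta[w](m-n)$, so
Lemma \ref{lem:decay} with $N=d+1$ and Schur's test give
\begin{equation}\label{eq:trace}
\|R_{j,\theta}^\pm\|\ll1 .
\end{equation}
We also need a bound from below.

\begin{lemma}\label{lem:gram}
There is $c_*>0$, independent of $\lambda$, with the following
property. If $S\subset\vE_j^+$ lies in an affine hyperplane and
$f=\sum_{m\in S}a_me(m\cdot x)$, then
\[
Q(f):=\int\chi_j(u)\,|f(X_{\theta_0}(u))|^2du\ \ge\ c_*\|a\|^2 .
\]
\end{lemma}

\begin{proof}
For $l=0,\dots,d-1$ we find a constant $c_l>0$ that works when
$\dim\aff S\le l$. We can take $c_0=\int\chi_j$. Suppose that
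$c_{l-1}$ has been found and that $\dim\aff S=l$. Write
$f=\sum_Kf_K$ according to the $\rho$-clusters $K$ of $S$. We have
\begin{equation}\label{eq:Q}
Q(f)=\sum_{m,n\in S}\bar a_ma_nI_{\theta_0}[\chi_j](m-n).
\end{equation}
By Lemma \ref{lem:decay} and Schur's test, the terms with $m,n$ in
different clusters contribute $O(\rho^{-1}\|a\|^2)$. Fix $\rho$,
depending on $c_{l-1}$, so that
\[
Q(f)\ge\sum_KQ(f_K)-\tfrac12c_{l-1}\|a\|^2 .
\]
If $\dim\aff K<l$ for every cluster, this gives
$Q(f)\ge\frac12c_{l-1}\|a\|^2$.

Otherwise $S\subset\aff K$ for some cluster $K$. By the two parts of
Lemma \ref{lem:cluster}, the diameter of $S$ is then bounded in terms
of $\rho$. So $S$ is a translate of one of finitely many sets. The
matrix in \eqref{eq:Q} is unchanged when $S$ is translated, and it
therefore suffices to show that $Q(f)=0$ implies $f=0$. Choose
$v\ne0$ orthogonal to all differences of points of $S$. Then $|f|$ is
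constant on lines parallel to $v$. Since the Gauss map is open, $v$ is
transversal to $\Sigma_{\theta_0}$ at some point where $\chi_j>0$. If
$Q(f)=0$, it follows that $f$ vanishes on an open subset of $\R^d$,
and so $f=0$.
\end{proof}

\section{The Reflection Matrix}\label{sec:reflection}

Let $\rho\ge1$ be a parameter, and suppose that $\lambda$ is large in
terms of $\rho$. By Lemma \ref{lem:cluster}(ii), the $\rho$-clusters
of $\vE$ have diameter $O_\rho(1)$. Each of them lies in an affine
hyperplane, since otherwise Lemma \ref{lem:cluster}(i) would bound
$\lambda$. By \eqref{eq:cover}, each of them is contained in some
$\vE_j^+$. Choose one such $j$ for each cluster. Write $K(m)$ for the
cluster containing $m$, and $j(m)$ for its index.

Consider the following matrices, with rows and columns indexed by
$\vE$. First,
\[
A_\theta(m,n)=I_\theta[\chi_{j(m)}](m-n),\qquad
A_\theta=A_\theta^{\dir}+A_\theta^{\rfl},
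\]
where the reflected part $A_\theta^{\rfl}$ consists of the entries
with $n\in\vE_{j(m)}^-$. Second,
\[
H(m,n)=\begin{cases}A_{\theta_0}(m,n),&n\in K(m),\\
0,&n\notin K(m).\end{cases}
\]
The matrix $H$ is block diagonal, and its blocks are the matrices of
the forms \eqref{eq:Q} with $S$ a cluster. By Lemma \ref{lem:gram},
$\|H^{-1}\|\le1/c_*$. We define the \emph{reflection matrix}
\begin{equation}\label{eq:G}
G_\theta=-H^{-1}A_\theta^{\rfl}.
\end{equation}

\begin{proposition}\label{prop:G}
For $\theta,\theta'\in\Theta_1$ we have
\begin{equation}\label{eq:Gbound}
\|G_\theta\|\ll1,\qquad
\|G_\theta-G_{\theta'}\|\ll\lambda|\theta-\theta'|,
\end{equation}
and every eigenfunction \eqref{eq:phi} satisfies
\begin{equation}\label{eq:Gfix}
\|G_\theta a-a\|\ll\|\vp\|_{L^2(\Sigma_\theta)}
+\big(\rho^{-1}+|\theta-\theta_0|\big)\|a\| .
\end{equation}
The implied constants do not depend on $\rho$.
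\end{proposition}

\begin{proof}
For a weight $w$ supported in $\supp\chi_j$, the matrix with entries
$I_\theta[w](m-n)$, $m\in\vE_j^+$, $n\in\vE_j^-$, is
$(R_{j,\theta}^+)^*wR_{j,\theta}^-$. By \eqref{eq:trace} its norm is
$O(\|w\|_\infty)$. The rows of $A_\theta^{\rfl}$ with $j(m)=j$ are
rows of this matrix with $w=\chi_j$, extended by zero. As there are
only $2d$ values of $j$, we get $\|A^{\rfl}_\theta\|\ll1$. For
$|\tau|=1$, writing $X_{\theta,s}$ for the components of $X_\theta$,
\begin{equation}\label{eq:deriv}
\partial_\tau I_\theta[\chi_j](m-n)=-2\pi i\sum_{s=1}^d(m_s-n_s)\,
I_\theta[\chi_j\,\partial_\tau X_{\theta,s}](m-n).
\end{equation}
Multiplication by $m_s$ or $n_s$ has norm at most $\lambda$, so
$\|\partial_\tau A_\theta^{\rfl}\|\ll\lambda$. This proves
\eqref{eq:Gbound}.

For \eqref{eq:Gfix} we use the identity
\[
a-G_\theta a=H^{-1}\big(A_\theta a+(H-A_\theta^{\dir})a\big).
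\]
If $j(m)=j$, then
\[
(A_\theta a)_m=\int\chi_j(u)\,\vp(X_\theta(u))\,
e\big(-m\cdot X_\theta(u)\big)\,du
=\big((R_{j,\theta}^+)^*(\chi_j\,\vp\circ X_\theta)\big)_m .
\]
Hence $\|A_\theta a\|\ll\|\vp\|_{L^2(\Sigma_\theta)}$ by
\eqref{eq:trace}.

Lemma \ref{lem:decay} applies to all entries of $A_\theta^{\dir}$.
Together with \eqref{eq:deriv}, it shows that the entries of
$A_\theta^{\dir}-A_{\theta_0}^{\dir}$ are
$O(|\theta-\theta_0|(1+|m-n|)^{-d-1})$. Since
$K(m)\subset\vE_{j(m)}^+$ is disjoint from $\vE_{j(m)}^-$, the matrix
$A_{\theta_0}^{\dir}-H$ vanishes for $n\in K(m)$, and in particular
for $|m-n|\le\rho$. Its other entries are $O(|m-n|^{-d-1})$. Schur's
test gives $\|H-A_\theta^{\dir}\|\ll\rho^{-1}+|\theta-\theta_0|$, and
\eqref{eq:Gfix} follows.
\end{proof}

\section{A Mean Value Estimate for Products}\label{sec:mean}

Carry out the construction of Sections \ref{sec:trans} and
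\ref{sec:reflection} for each $b=1,\dots,B$, with the same $\rho$ and
the same ball $\Theta_1$. We mark the resulting objects with a
superscript $(b)$, and put
\[
\Pi_\theta=G_\theta^{(B)}\cdots G_\theta^{(1)} .
\]
Fix $0\le\psi\in C_c^\infty(\Theta_1)$ equal to $1$ on the concentric
ball of half the radius.

\begin{proposition}\label{prop:mean}
For $\lambda$ large in terms of $\rho$,
\[
\int\|\Pi_\theta\|_{\HS}^2\,\psi(\theta)\,d\theta
\ll_{\rho,\ve}\lambda^{d-2-B+\ve}.
\]
\end{proposition}

\begin{proof}
In this proof the constants may depend on $\rho$. Expand the product
using \eqref{eq:G}, and recall that $(H^{(b)})^{-1}$ is block diagonal
with bounded entries. The $(m_B,m_0)$ entry of $\Pi_\theta$ becomes a
sum over \emph{paths}
\[
p=(m_0,m_1',m_1,\dots,m_B',m_B)
\]
of points of $\vE$ such that, with $j_b=j^{(b)}(m_b)$,
\[
m_b'\in K(m_b),\qquad m_{b-1}\in(\vE_{j_b}^-)^{(b)}
\qquad(1\le b\le B).
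\]
Put $\eta_b(p)=m_b'-m_{b-1}$. The contribution of $p$ is
\begin{equation}\label{eq:path}
c(p)\prod_{b=1}^BI_\theta[\chi_{j_b}^{(b)}]\big(\eta_b(p)\big),
\end{equation}
where $c(p)\ll1$ does not depend on $\theta$. Since
$m_b'\in(\vE_{j_b}^+)^{(b)}$, we have $|\eta_b(p)|\gg\lambda$.
Clusters have $O(1)$ points, so the total number of paths is
$O((\#\vE)^{B+1})$.

If $\eta_b(p)\notin\Gamma_b$ for some $b$, then \eqref{eq:path} is
$O(\lambda^{-N})$ for every $N$, by Lemma \ref{lem:stat}(i). As the
number of paths is polynomial in $\lambda$, we may discard these. For
the other paths, Lemma \ref{lem:stat}(ii) puts \eqref{eq:path} in the
form
\[
e\Big(-\sum_bh_b\big(\theta,\eta_b(p)\big)\Big)\,\beta_p(\theta),
\qquad
\partial^\alpha\beta_p\ll_\alpha\lambda^{-(d-1)B/2}.
\]
It remains to bound the sum, over pairs of such paths $p,\tilde p$
with the same endpoints, of
\[
J(p,\tilde p)=\int e\big(-\Psi(\theta)\big)\,
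\beta_p(\theta)\overline{\beta_{\tilde p}(\theta)}\,
\psi(\theta)\,d\theta .
\]
Here $\Psi$ is the phase of Lemma \ref{lem:phase} for the tuples
$\boldsymbol\eta(p)$ and $\boldsymbol\eta(\tilde p)$. By that lemma
and repeated integration by parts \cite[Theorem 7.7.1]{Ho},
\[
J(p,\tilde p)\ll\lambda^{-(d-1)B}
\big(1+|\boldsymbol\eta(p)-\boldsymbol\eta(\tilde p)|\big)^{-dB-1}.
\]

Fix $p$. This fixes the starting point of $\tilde p$. For a given
value of $\boldsymbol\eta(\tilde p)\in\Z^{dB}$ there are then only
$O(1)$ paths $\tilde p$, because $\tilde m_{b-1}$ and $\tilde\eta_b$
determine $\tilde m_b'$, and $\tilde m_b$ lies in the cluster of
$\tilde m_b'$. Hence
$\sum_{\tilde p}|J(p,\tilde p)|\ll\lambda^{-(d-1)B}$. Summing over $p$
and using \eqref{eq:count}, we obtain the bound
\[
(\#\vE)^{B+1}\lambda^{-(d-1)B}
\ll_\ve\lambda^{(d-2)(B+1)-(d-1)B+\ve}=\lambda^{d-2-B+\ve}.
\qedhere
\]
\end{proof}

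\section{Restriction Lower Bounds}\label{sec:lower}

We prove Theorem \ref{thm:flex}. Apply Proposition \ref{prop:G} to
each term of
\[
\Pi_\theta a-a=\sum_{b=1}^B
G_\theta^{(B)}\cdots G_\theta^{(b+1)}\big(G_\theta^{(b)}a-a\big),
\]
and to the similar expansion of $\Pi_\theta-\Pi_{\theta'}$. This gives
a constant $C_1\ge1$, independent of $\rho$, such that
\begin{gather}
\|\Pi_\theta a-a\|\le C_1\Big(\|\vp\|_{L^2(\Sigma_\theta)}
+\big(\rho^{-1}+|\theta-\theta_0|\big)\|a\|\Big),\label{eq:Pfix}\\
\|\Pi_\theta-\Pi_{\theta'}\|\le C_1\lambda|\theta-\theta'| .
\label{eq:Plip}
\end{gather}
Now fix $c=1/(12C_1)$ and $\rho=1/c$. Let $\Theta_0$ be a ball about
$\theta_0$ whose radius is at most $c$ and at most a quarter of that
of $\Theta_1$. Let $Z_\lambda$ be the set of $\theta\in\Theta_0$ for
which some eigenfunction of frequency $\lambda$ has
\[
\|\vp\|_{L^2(\Sigma_\theta)}<c\|\vp\|_2 ,
\]
and let $Z$ be the set of $\theta$ that lie in $Z_\lambda$ for
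infinitely many $\lambda$. The asserted lower bound holds on
$\Theta_0\setminus Z$, so we have only to estimate the dimension of
$Z$.

Let $\lambda$ be large and $\theta\in Z_\lambda$. By \eqref{eq:Pfix}
there is $a\ne0$ with $\|\Pi_\theta a-a\|\le\frac14\|a\|$, whence
$\|\Pi_\theta\|\ge\frac34$. By \eqref{eq:Plip},
\[
\|\Pi_{\theta'}\|_{\HS}\ge\|\Pi_{\theta'}\|\ge\tfrac12
\qquad\text{for }|\theta'-\theta|\le r_\lambda:=\frac1{4C_1\lambda}.
\]
Take a maximal $2r_\lambda$-separated subset of $Z_\lambda$, and let
$N_\lambda$ be its cardinality. The open balls of radius $r_\lambda$
about its points are disjoint, and $\psi=1$ on them. So
Proposition \ref{prop:mean} gives
\[
N_\lambda\ll_\ve\lambda^{D+d-2-B+\ve}.
\]
The balls of radius $2r_\lambda$ about the same points cover
$Z_\lambda$. If $s>D+d-B$ and $\ve$ is small enough, then
\[
\sum_{\lambda^2\in\Z,\ \lambda>\Lambda}N_\lambda r_\lambda^s
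\ll\sum_{n>\Lambda^2}n^{-1+(D+d-B-s+\ve)/2}\longrightarrow0
\qquad(\Lambda\to\infty).
\]
Thus the $s$-dimensional Hausdorff measure of $Z$ is zero, and
$\dim_HZ\le D+d-B$. This proves Theorem \ref{thm:flex}. \qed

\section{Flexible Families}\label{sec:families}

\begin{lemma}\label{lem:interp}
Let $M\subset\R^d$ be a curved hypersurface, let $q\ge1$, and put
$B=\binom{q+d-1}{d-1}+1$. There are points $x_1,\dots,x_B\in M$ and
polynomials $\ell_1,\dots,\ell_B$ of degree at most $q$ such that
$\ell_b(x_{b'})=\delta_{bb'}$.
\end{lemma}

\begin{proof}
We must show that the restrictions to $M$ of the polynomials of degree
at most $q$ span a space of dimension at least $B$. We may assume that
$M$ is a graph $x_d=g(x')$ over a ball in $\R^{d-1}$. The polynomials
in $x'$ give a subspace of dimension $B-1$. If this were the whole
space, both $g$ and $g^q$ would be polynomials in $x'$ of degree at
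most $q$. Then $g$ would be affine, contrary to the curvature
assumption.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The upper bound is \eqref{eq:upper}. For the lower bound, let $M$ be a
nonempty open subset of the interior of $\Sigma$, and consider the
family $X_F=F|_M$, $F\in\mathcal O$. Take $B$, $x_b$ and $\ell_b$ from
Lemma \ref{lem:interp} with $q=\lfloor k/2\rfloor$. We claim that the
family is $B$-flexible at every $F\in\mathcal O$.

For $v\in\R^d$, the polynomial map $\tau=\ell_b^2\,v$ has degree at
most $k$, and its normal velocity is
\[
V_\tau=\ell_b^2\ (v\cdot\nu_F).
\]
This vanishes, together with its differential, at $x_{b'}$ for
$b'\ne b$. At $x_b$,
\[
V_\tau=v\cdot\nu_F,\qquad
dV_\tau=2(v\cdot\nu_F)\,d\ell_b+v\cdot d\nu_F .
\]
If both vanish, then $v$ is orthogonal to $\nu_F$ and to the range of
$d\nu_F$. That range is $\nu_F^\perp$ because $F(\Sigma)$ is curved,
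so $v=0$. Thus $v\mapsto(V_\tau(x_b),dV_\tau(x_b))$ is an injective
map between spaces of dimension $d$, and hence is onto. The claim
follows.

Cover $\mathcal O$ by countably many of the balls given by
Theorem \ref{thm:flex}. We find that the lower bound holds on $F(M)$
for all $F$ outside a set of codimension at least $B-d$, which is the
number \eqref{eq:codim}. Finally, let $M$ run through a countable base
for the topology of the interior of $\Sigma$, and take the union of
the exceptional sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alg}]
Again only the lower bound needs proof. Write
$\Sigma_P=\{P=0,\ \nabla P\ne0\}$. For an open ball
$\Omega\subset\R^d$, let $\mathcal O_\Omega$ be the open set of
polynomials $P$ of degree at most $k$ for which $\Sigma_P\cap\Omega$
has a point of nonzero curvature. Let $P_0\in\mathcal O_\Omega$. By
the implicit function theorem there is a smooth family of embeddings
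$X_P:M\to\Sigma_P\cap\Omega$, defined for $P$ near $P_0$, with
$X_{P_0}(M)$ curved. Differentiating $P(X_P)=0$ in the direction of a
polynomial $\tau$, and taking $\nu=\nabla P/|\nabla P|$, we get
\[
V_\tau=-\frac{\tau}{|\nabla P|}\circ X_P .
\]
Apply Lemma \ref{lem:interp} to $X_{P_0}(M)$ with $q=1$, so that
$B=d+1$. The polynomials $\tau=\ell_b^2\,\ell$, with $\ell$ affine,
have degree at most $3$. They vanish to second order at $x_{b'}$ for
$b'\ne b$, while their value and gradient at $x_b$ can be prescribed
freely. Hence the family is $(d+1)$-flexible at $P_0$.

By Theorem \ref{thm:flex} and a countable covering, the lower bound
holds on $\Sigma_P\cap\Omega$ for almost every
$P\in\mathcal O_\Omega$. Discard the exceptional sets for all balls
$\Omega$ with rational centre and radius. If $P$ is one of the
remaining polynomials and $\Sigma\subset\Sigma_P$ is a curved
hypersurface, then for one of these balls $\Sigma_P\cap\Omega$ is
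nonempty and contained in $\Sigma$. So the lower bound holds on
$\Sigma$.
\end{proof}

\end{document}
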